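# Expansion of discretized sets by analytic webs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine which finite families of analytic maps on $\mathbb R^n$, in simple position, expand discretized sets by a power of the scale beyond the Brascamp–Lieb bound. The only obstruction is that the fibres of all the maps become parallel affine subspaces in some system of coordinates. For analytic maps, this extends the planar theorem of Raz and Zahl to every dimension and all ranks. It also gives a discretized Elekes–Szabó theorem in any number of variables and any codimension.

## 1. Introduction

A set of dimension $\alpha$ in $\mathbb R^n$ has an image of dimension at least $\frac mn\alpha$ under most maps of rank $m$, and many arguments in fractal geometry and dynamics need a small gain over this value. Bourgain [6] obtained such a gain for orthogonal projections of rank one, He [8] for projections of any rank, and Shmerkin [15] for nonlinear maps. These theorems require a family of maps of positive dimension. Finitely many linear maps never give a gain.

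Raz and Zahl [14] discovered that finitely many nonlinear functions on the plane do give a gain, provided they cannot be straightened simultaneously. To our knowledge, no such criterion was available in dimension three or more. We prove one here, in every dimension and for maps of arbitrary ranks.

### 1.1. Statement of the main result

Let $\Omega\subset\mathbb R^n$ be open. A *web* on $\Omega$ consists of real analytic maps $\varphi_1,\dots,\varphi_k$ from $\Omega$ to Euclidean spaces, of constant ranks $0<m_i<n$, and weights $p_i>0$ with $\sum_i p_im_i=n$. Let $V_i(x)\subset(\mathbb R^n)^*$ be the row space of $d\varphi_i(x)$. The web is *simple* if at every point $x$,

$$\sum_i p_i\dim(M\cap V_i(x))<\dim M\quad\text{for all subspaces }0\ne M\subsetneq(\mathbb R^n)^*.\tag{1}$$

Equivalently, $\sum_ip_i\dim d\varphi_i(x)U>\dim U$ for all $0\neq U\subsetneq\mathbb R^n$. This is simplicity of the Brascamp–Lieb datum in the sense of [4]. With equal weights, it holds for any $k>n$ functions whose gradients are in general position, and for any $k>n$ foliations by curves whose tangents are in general position.

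The web is *parallelizable near a point* if there are analytic coordinates near that point in which every $V_i$ is constant. We write $\mathcal N_\delta(A)$ for the least number of $\delta$-balls covering $A$.

**Theorem 1.** *Consider a simple web on $\Omega$ that is not parallelizable near any point. Given a compact set $K\subset\Omega$, $0<\alpha<n$ and $\kappa>0$, there is $\epsilon>0$ with the following property for all small $\delta$. If $A\subset K$ satisfies*

$$\mathcal N_\delta(A)\ge\delta^{-\alpha+\epsilon},\qquad \mathcal N_\delta(A\cap \mathbf B(x,\rho))\le\delta^{-\epsilon}\rho^\kappa\mathcal N_\delta(A)\quad(x\in\mathbb R^n,\ \rho\ge\delta),$$

*then*

$$\prod_i\mathcal N_\delta(\varphi_i(A))^{p_i}\ge\delta^{-\alpha-\epsilon}.$$

The exponent $\alpha$, up to an arbitrarily small loss, comes from the nonlinear Brascamp–Lieb inequality [3]. The gain $\epsilon$ is the new point. If all ranks equal $m$, some image has covering number at least $\delta^{-\frac mn(\alpha+\epsilon)}$. This is the conclusion of He's theorem, now for a finite family. The set $A$ is only required to avoid concentration in balls.

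### 1.2. Fractal geometric consequences

The criterion is also necessary. We write $\dim_H$ and $\dim_P$ for Hausdorff and packing dimension.

**Theorem 2.** *For a simple web on $\Omega$ and $0<\alpha<n$, the following are equivalent.*

1. *The web is not parallelizable near any point.*
2. *For every compact $K\subset\Omega$ there is $\epsilon>0$ such that $\sum_ip_i\dim_P\varphi_i(A)\ge\alpha+\epsilon$ for all Borel sets $A\subset K$ with $\dim_HA=\alpha$.*

**Corollary 3.** *Let $n\ge3$ and $0<\alpha<n$. Let $a_1,\dots,a_k\in\mathbb R^n$ be such that any $n+1$ of them are affinely independent, and let $K$ be a compact set missing the hyperplanes they span. There is $\epsilon>0$ such that, for every Borel set $A\subset K$ with $\dim_HA=\alpha$:*

1. *if $k=n+1$, some distance set $\{|x-a_i|:x\in A\}$ has packing dimension at least $\frac\alpha n+\epsilon$;*
2. *if $k=n+2$, the radial projection of $A$ from some $a_i$ has packing dimension at least $\frac{n-1}n\alpha+\epsilon$.*

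*For $k=n+1$, the second conclusion fails whenever $K$ has interior.*

### 1.3. Combinatorial motivation

Elekes and Szabó [7] showed that an algebraic surface containing very many points of a product of three finite sets comes from a group law. Bays and Breuillard [1] extended this to varieties of any dimension and codimension. Raz and Zahl [14] proved a discretized version for surfaces in $\mathbb R^3$. Theorem 1 gives the corresponding extension of their result.

**Corollary 4.** *Let $2\le n<k$, and let $Z\subset\mathbb R^k$ be an analytic submanifold of dimension $n$ on which any $n$ of the coordinates are local coordinates. Suppose no open piece of $Z$ becomes affine after analytic changes of the individual coordinates. Given a compact $K\subset Z$ and $0<\beta<1$, there is $\epsilon>0$ such that, for small $\delta$,*

$$\mathcal N_\delta\bigl(K\cap(S_1\times\dots\times S_k)\bigr)\le\delta^{-n\beta+\epsilon}$$

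*whenever $\mathcal N_\delta(S_i\cap \mathbf B(x,\rho))\le\delta^{-\epsilon}(\rho/\delta)^\beta$ for all $i$, $x$ and $\rho\geq\delta$.*

Our results have two limitations. The value of $\epsilon$ is ineffective. Webs that are not simple are not treated, and these include the web $(x,y,xy)$ of a Lie group of dimension at least two.

### 1.4. Strategy of the proof

The main idea is taken from He [8]. He takes independent copies of a random subspace on which a set has a projection of critical size, and forms their sums and intersections. Submodularity keeps the projections critical, and the problem is brought down to projections from $\mathbb R^{2l}$ to $\mathbb R^l$. There a sum-product theorem applies, which we also use.

**Theorem 5** (He [9, Theorem 3]). *Given $l\geq1$, $\kappa>0$ and $\beta<l$, there is $\epsilon>0$ such that the following holds for small $\delta$. Let $\mathcal A\subset\operatorname{End}(\mathbb R^l)$ and $X\subset\mathbb R^l$ lie in the balls of radius $\delta^{-\epsilon}$ about $0$. Suppose that:*

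- *$\mathcal N_\rho(\mathcal A),\ \mathcal N_\rho(X)\ge\delta^\epsilon\rho^{-\kappa}$ for all $\rho\ge\delta$, and $\mathcal N_\delta(X)\le\delta^{-\beta-\epsilon}$;*
- *for each subspace $0\ne W\subsetneq\mathbb R^l$ there are $a\in\mathcal A$ and $w\in W$ with $|w|\le1$ and $d(aw,W)\ge\delta^\epsilon$.*

*Then $\mathcal N_\delta(X+X)+\max_{a\in\mathcal A}\mathcal N_\delta(X+aX)\ge\delta^{-\epsilon}\mathcal N_\delta(X)$.*

A finite web comes with no random subspace. We produce one by moving a typical point of the set along the fibres of the maps. Suppose there is no gain, and call a field of cotangent subspaces *tight* if the small pieces of the set have projections of critical size along it. The proof has four steps.

1. Sums and intersections of tight fields are tight. This remains true on the manifolds obtained by gluing copies of $\Omega$ along fibres (Section 3 and Lemma 15).
2. By simplicity, the tight fields form a projective geometry, coordinatized by an irreducible set of $l\times l$ matrices.
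3. A tight field that moves along a fibre gives a varying matrix, and contradicts Theorem 5 (Propositions 14 and 16).
4. We join two independent points by a path that follows the fibres. By step 3, the resulting identifications of cotangent spaces do not depend on the path. They give a closed coframe in which the web is constant.

The use of coarse dimension and projective geometries for Elekes–Szabó problems is due to Hrushovski [11] and Bays–Breuillard [1]. Section 3.1 is a form of the local entropy averages of Hochman and Shmerkin [10].

## 2. Preliminaries

Until the end of Section 4 we assume that the conclusion of Theorem 1 fails for a simple web and some $K,\alpha,\kappa$. We will show that the web is parallelizable near some point.

### 2.1. Notation and basic definitions

Take counterexamples $A_\nu$ at scales $\delta_\nu\to0$, with $\epsilon_\nu\to0$. Replace $A_\nu$ by a maximal $\delta_\nu$-separated subset, and then by its part in a most populated ball of radius $1/\log(1/\delta_\nu)$. This costs a factor $\delta_\nu^{o(1)}$. Along a subsequence the balls converge to a point of $K$, which we take as the origin. Keeping only $m_i$ coordinates of $\varphi_i$ and translating, we may assume that $\varphi_i$ is a submersion near $0$ with $\varphi_i(0)=0$.

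Fix a countable family of analytic germs at the origins of the spaces $\mathbb R^N$. We require it to contain the coordinates and the $\varphi_i$, and to be closed under ring operations, differentiation, composition and inversion of diffeomorphisms. Call these germs *named*.

Consider the real field with the exponential, the integer part, representatives of the named germs, and the finite subsets of each $\mathbb R^N$ with membership and cardinality. We work in a nonprincipal ultrapower of this structure over $\mathbb N$, which is $\aleph_1$-saturated. The sequences above define an infinitesimal $\delta$ and a hyperfinite set $A$. We add both to the language.

**Entropy.** For a hyperfinite set $S$, let $\dim S$ be the standard part of $\log|S|/\log(1/\delta)$. For a tuple $a$ and a countable parameter set $B$, put

$$H(a/B)=\inf\{\dim S: a\in S,\ S\text{ definable over }B\}.$$

This is Hrushovski's coarse dimension. A *copy* of $a$ over $B$ is a tuple of the same type over $B$. We use the following facts for tuples of finite entropy; see [11], [1, §2.1] and [2, §2].

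- $H(a/B)$ depends only on the type of $a$ over $B$ and decreases when $B$ grows. Moreover $H(a,b/B)=H(a/B)+H(b/Ba)$.
- If $B\subset B'$, some copy $a'$ of $a$ over $B$ is *independent* of $B'$, meaning that $H(a'/B')=H(a/B)$. One may instead keep $a$ and replace $B'$ by a copy.
- A hyperfinite set $S$ definable over $B$ contains some $a$ with $H(a/B)=\dim S$. The copies of any $a$ over $B$ include a hyperfinite set of dimension $H(a/B)$.

Say that $b$ *determines* $a$ over $B$ if $H(a/Bb)=0$. Adding to $B$ a tuple that it determines changes no entropy. If each of $a$ and $b$ determines $c$ over $B$, additivity gives

$$H(c/B)+H(a,b/B)\le H(a/B)+H(b/B).\tag{2}$$

**Scales.** Let $\mathcal O$ be the ring of numbers bounded by $\delta^{-\epsilon}$ for every standard $\epsilon>0$. Its maximal ideal $\mathfrak m$ consists of the numbers bounded by $\delta^\epsilon$ for some standard $\epsilon>0$. Let $\mathbb F=\mathcal O/\mathfrak m$, and denote reduction by a bar.

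For $z\in\mathcal O^N$ and rational $t\in[0,1]$, let $[z]_t$ be the coordinatewise rounding of $z$ to $\delta^t\mathbb Z^N$. Put $H_t(z/B)=H([z]_t/B)$. This is a nondecreasing $N$-Lipschitz function of $t$ that vanishes at $0$. For $r<t$,

$$H_t(z/B)=H_r(z/B)+H_t(z/B[z]_r).$$

Call a definable map $f$ *tame at $z$* if $f$ and its derivatives up to order two take values in $\mathcal O$ on $z+\mathfrak m^N$. Named germs are tame at infinitesimal points. If $f$ is tame and definable over $B$, then $[z]_t$ determines $[f(z)]_t$ over $B$.

Suppose also that $[z]_r\in B$ and $0<r<t$. Since $z-[z]_r\in\delta^r\mathcal O^N$, we have two rules.

- **(L1)** If $t\le2r$, then $[f(z)]_t$ and $[df([z]_r)z]_t$ determine each other over $B$. This is Taylor's formula.
- **(L2)** Let $P,P'$ be matrices over $\mathcal O$, definable over $B$, such that $P-P'$ has entries in $\delta^{t-r}\mathcal O$. Then $[Pz]_t$ and $[P'z]_t$ determine each other over $B$.

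Fix $x\in A$ with $H(x)=\dim A$. The hypotheses on the counterexamples give

$$\sum_ip_iH_1(\varphi_i(x))\le\alpha\le H_1(x),\qquad H_t(x)\ge\kappa t.\tag{3}$$

Set $\sigma(t)=H_t(x)/n$ and $\Delta(r,t)=\sigma(t)-\sigma(r)$.

At any infinitesimal point, the reductions $\bar V_i$ satisfy (1) over $\mathbb F$. Indeed, lift a subspace $M\subset\mathbb F^n$ to a subspace with an orthonormal basis, and let $M_0$ be its standard part. A minor with nonzero standard part is a unit of $\mathcal O$. Hence $\dim(M\cap\bar V_i)\le\dim(M_0\cap V_i(0))$.

### 2.2. Lattices of subspaces

Let $E$ be an $n$-dimensional vector space over a field, with subspaces $V_i$ of dimensions $m_i$ satisfying (1). Let $\mathcal L$ be a family of subspaces that contains $0$, $E$ and the $V_i$, and is closed under sums and intersections. A function $h$ on $\mathcal L$ is *submodular* if

$$h(M+M')+h(M\cap M')\le h(M)+h(M').$$

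The next lemma is the usual Harder–Narasimhan argument.

**Lemma 6.** *If $h\geq0$ is submodular and $h(0)=0$, then $\sum_ip_ih(V_i)\ge h(E)$. In case of equality, $h(M)\ge\frac{\dim M}nh(E)$ for all $M\in\mathcal L$.*

*Proof.* Let $s_1=\inf_{M\ne0}h(M)/\dim M$, and call $h(M)-s_1\dim M\ge0$ the defect of $M$. Consider the largest dimension in which defects are arbitrarily small. The defect of $M+M'$ is at most the sum of the defects of $M$ and $M'$. So any two subspaces of that dimension with small enough defect coincide. Hence there is a largest subspace $E_1\neq0$ of defect zero.

Repeating this with $h-h(E_1)$ above $E_1$, we obtain a flag $0=E_0\subsetneq\dots\subsetneq E_e=E$ with slopes $s_1<\dots<s_e$. For any $M$,

$$h(M\cap E_j)-h(M\cap E_{j-1})\ge h(M\cap E_j+E_{j-1})-h(E_{j-1})\ge s_j\dim\frac{M\cap E_j}{M\cap E_{j-1}}.$$

Summing over $j$ gives

$$h(M)\ge s_e\dim M-\sum_{j<e}(s_{j+1}-s_j)\dim(M\cap E_j),$$

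with equality for $M=E$. Therefore

$$\sum_ip_ih(V_i)-h(E)\ge\sum_{j<e}(s_{j+1}-s_j)\Bigl(\dim E_j-\sum_ip_i\dim(V_i\cap E_j)\Bigr).$$

By (1), the right side is positive unless $e=1$. Both claims follow. ∎

We recall some facts about modular lattices of finite length [5, Chapter IV]. An *atom* is a minimal nonzero element. Such a lattice is complemented if and only if its top is a sum of atoms, and if and only if its bottom is an intersection of maximal proper elements. Intervals of a complemented lattice are complemented.

Two atoms are *perspective* if they are equal or their sum contains a third atom. In a complemented lattice this is an equivalence relation, and the lattice is the direct product of the intervals spanned by the classes.

Call a subspace in a lattice *homogeneous* if it is a sum of atoms and all its atoms are perspective. Its atoms then have the same dimension. By the product decomposition, a sum of two homogeneous subspaces with nonzero intersection is homogeneous.

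**Lemma 7.** *The space $E$ is homogeneous in $\mathcal L$.*

*Proof.* For $M\in\mathcal L$, let $\operatorname{rad}M$ be the intersection of the maximal proper elements below $M$, with $\operatorname{rad}0=0$. An interval $[M',M]$ is complemented exactly when $M'\supset\operatorname{rad}M$.

If $M'\subset M$, then $[M'\cap\operatorname{rad}M,\,M']$ is isomorphic to an interval of $[\operatorname{rad}M,\,M]$. So $\operatorname{rad}M'\subset\operatorname{rad}M$.

For arbitrary $M,M'$, put $R=\operatorname{rad}M+\operatorname{rad}M'$. The interval $[R,\,M+R]\cong[M\cap R,\,M]$ is complemented, and likewise for $M'$. So $M+M'$ is a sum of atoms above $R$, and $\operatorname{rad}(M+M')\subset R$.

These two facts show that $\dim\operatorname{rad}$ is submodular. By Lemma 6,

$$\sum_ip_i\dim(V_i\cap\operatorname{rad}E)\ge\sum_ip_i\dim\operatorname{rad}V_i\ge\dim\operatorname{rad}E.$$

Since $\operatorname{rad}E\ne E$, condition (1) forces $\operatorname{rad}E=0$. Thus $\mathcal L$ is complemented.

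If there were several classes of atoms, we would have a nontrivial decomposition $E=E'\oplus E''$ with $V_i=(V_i\cap E')\oplus(V_i\cap E'')$ for all $i$. Adding (1) for $E'$ and $E''$ would give $n<n$. ∎

### 2.3. Additive combinatorial tools

We need one consequence of the Balog–Szemerédi–Gowers theorem and the Plünnecke–Ruzsa inequality [16, Theorem 2.29 and §6.5].

**Lemma 8.** *Let $U,V$ be subsets of an abelian group with at most $T$ elements each. Let $\Gamma\subset U\times V$ have at least $T^2/Q$ elements, where $Q\geq2$, and suppose that $u-v$ takes at most $T$ values on $\Gamma$. Then some $X\subset V$ satisfies $|X|\ge Q^{-O(1)}T$ and $|X+X|\le Q^{O(1)}T$.*

## 3. Technical lemmata

### 3.1. Entropy along a subspace

Subspaces may meet at angles that are powers of $\delta$, and this spoils submodularity. We avoid the difficulty by subdividing the range of scales.

Let $z\in\mathcal O^N$ be infinitesimal, let $0<r<t\le1$, and suppose $[z]_r\in B$. A subspace $M\subset\mathbb F^N$ is *defined over $B$* if it has a basis given by the rows of $\bar P$, where $P$ is a matrix over $\mathcal O$ definable over $B$. Such subspaces form a lattice. Put

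$$h(M)=\inf\sum_jH_{r_{j+1}}\bigl(Pz\,/\,B[z]_{r_j}\bigr),\tag{4}$$

the infimum being over partitions $r=r_1<r_2<\dots<r_J=t$.

**Lemma 9.** *The function $h$ is well defined and submodular, and $h(\mathbb F^N)=H_t(z/B)$. If $f$ is tame at $z$ and definable over $B$, and $M$ is the row space of $\overline{df(z)}$, then $H_t(f(z)/B)\ge h(M)$. A named change of coordinates transforms $h$ by its differential.*

*Proof.* By additivity, the sum in (4) decreases under refinement. Suppose the rows of $\bar P'$ lie in the row space of $\bar P$. By Cramer's rule, $P'\equiv QP\pmod{\mathfrak m}$ for a matrix $Q$ over $\mathcal O$ definable over $B$. For fine partitions, (L2) then shows that $[Pz]_{r_{j+1}}$ determines $[P'z]_{r_{j+1}}$ over $B[z]_{r_j}$.

Hence $h(M)$ does not depend on $P$. Applying (2) to each term of a common fine partition gives submodularity. For $M=\mathbb F^N$, every sum equals $H_t(z/B)$.

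For the statement about $f$, discard coordinates so that $\overline{df(z)}$ has independent rows. Then

$$H_t(f(z)/B)\ge\sum_jH_{r_{j+1}}\bigl(f(z)/B[z]_{r_j}\bigr).$$

When the mesh is at most $r$, rules (L1) and (L2) identify this with the sum in (4) for $P=df([z]_r)$. The same identification, applied to a matrix composed with a change of coordinates, proves the last claim. ∎

### 3.2. Balanced points

Call an infinitesimal $z\in\mathcal O^N$ *balanced* if both of the following hold.

- $H_t(z)=N\sigma(t)$ for all $t$.
- Whenever $0<r<t\le1$, $[z]_r\in B$ and $H_t(z/B)=N\Delta(r,t)$, the function (4) satisfies $h(M)\ge\Delta(r,t)\dim M$ for all $M$ defined over $B$.

This property depends only on the type of $[z]_1$, and is invariant under named changes of coordinates.

Let $z$ be balanced and $B$ as above. Let $f$ be tame and definable over $B$, with $\overline{df(z)}$ of rank $j$. Lemma 9 gives

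$$H_t(f(z)/B)\ge j\Delta(r,t).\tag{5}$$

If $f$ is definable without parameters, we may take $B=\{[z]_r\}$ and let $r\to0$, to get

$$H_t(f(z))\ge j\sigma(t).\tag{6}$$

A named submersion $f$ to $\mathbb R^a$, with $f(0)=0$, is *tight at $z$* if $H_1(f(z))\le a\sigma(1)$. Complete $w=f(z)$ to coordinates $z=(w,\theta)$. By (5),

$$H_t(w/[w]_r)\ge H_t(w/[z]_r)\ge a\Delta(r,t).$$

The left side is additive over consecutive ranges of scales. So tightness forces

$$H_t(w/[w]_r)=H_t(w/[z]_r)=a\Delta(r,t),\qquad H_t(\theta/[z]_r[w]_t)=(N-a)\Delta(r,t).\tag{7}$$

**Lemma 10.** *We have $\sigma(1)=\alpha/n$. The point $x$ is balanced, and each $\varphi_i$ is tight at $x$.*

*Proof.* Lemmata 9 and 6, with $B=\{[x]_r\}$, give

$$\sum_ip_iH_t\bigl(\varphi_i(x)/[\varphi_i(x)]_r\bigr)\ge\sum_ip_ih(\bar V_i)\ge H_t(x/[x]_r).$$

The inequality between the outer terms extends to $r=0$ by continuity. These terms are additive over consecutive ranges. By (3), they are therefore equal in every range, and $H_1(x)=\alpha$.

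Now let $B$ be as in the definition of a balanced point. Then

$$\sum_ip_ih(\bar V_i)\le\sum_ip_iH_t\bigl(\varphi_i(x)/[\varphi_i(x)]_r\bigr)=n\Delta(r,t)=h(\mathbb F^n).$$

The equality case of Lemma 6 shows that $x$ is balanced. Finally, (6) gives $H_1(\varphi_i(x))\ge m_i\sigma(1)$. The weighted sums of the two sides agree, so equality holds for each $i$. ∎

**Lemma 11.** *If $z$ is balanced and $g$ is a nonzero named germ, then $g(z)$ is a unit of $\mathcal O$.*

*Proof.* Some derivative of $g$ is nonzero at the origin, and so is a unit at $z$. If $g(z)\in\mathfrak m$, there is therefore a derivative $g'$ of $g$, possibly $g$ itself, with $g'(z)\in\mathfrak m$ and $\overline{dg'(z)}\ne0$. Then $H_t(g'(z))=0$ for small $t$. But (6) and (3) give $H_t(g'(z))\ge\sigma(t)>0$. ∎

### 3.3. Fibre products

**Lemma 12.** *Let $z'=(w,\theta')$ and $z''=(w,\theta'')$ be balanced, with $w$ tight at both. If $[\theta']_1$ and $[\theta'']_1$ are independent over $[w]_1$, then $z=(w,\theta',\theta'')$ is balanced.*

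*Proof.* Let $N',N'',N$ be the numbers of coordinates of $z',z'',z$. Independence and (7) give $H_1(z)=N\sigma(1)$. By (7), we also have $H_t(z/[z]_r)\le N\Delta(r,t)$ in every range. Hence $H_t(z)=N\sigma(t)$ for all $t$.

Let $[z]_r\in B$ and $H_t(z/B)=N\Delta(r,t)$. For a partition of $[r,t]$, put $B_j=B[z]_{r_j}$ and $\Delta_j=\Delta(r_j,r_{j+1})$. Each $H_{r_{j+1}}(z/B_j)$ is at most $N\Delta_j$, and their sum is $N\Delta(r,t)$. So each equals $N\Delta_j$.

By (7), $\theta''$ contributes at most $(N-N')\Delta_j$ once $z'$ is known. Therefore $H_{r_{j+1}}(z'/B_j)=N'\Delta_j$, and (5) applies to $z'$ over $B_j$. The same holds for $z''$.

Let $E',E''\subset\mathbb F^N$ be the spans of the coordinates of $z'$ and $z''$. Put $g=h-\Delta(r,t)\dim$. We have shown that $g\ge0$ on subspaces of $E'$ and of $E''$, and that $g$ vanishes at $E'$, $E''$ and $E'+E''=\mathbb F^N$. Two applications of submodularity give, for any $M$,

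$$g(M)\ge g(M+E')\ge g\bigl((M+E')\cap E''\bigr)\ge0.\qquad∎$$

### 3.4. A range of scales with room to grow

Extend $\sigma$ to $[0,1]$ by continuity.

**Lemma 13.** *There are $r_0\in(0,1)$ and $\kappa'>0$ such that, with $t_0=\min(2r_0,1)$ and $\tau=t_0-r_0$,*

$$\Delta(r_0,t_0)<\tau,\qquad\Delta(r_0,r_0+s)\ge\kappa's\quad(0\le s\le\tau).$$

*Proof.* Let $D\subset(0,1)$ be the set where $\sigma$ has positive lower right derivative. Since $\sigma$ is Lipschitz and positive on $(0,1]$, the set $D$ accumulates at $0$. As $\sigma$ is nondecreasing, every $r_0\in D$ satisfies the second condition for some $\kappa'$.

Suppose no point of $D$ satisfies the first. For $r\in D$, the function $\sigma$ then has slope one on $[r,\min(2r,1)]$, and the interior of this interval lies in $D$. By iteration, $\sigma$ has slope one on $[r,1]$. Letting $r\to0$ gives $\sigma(1)=1$, contrary to Lemma 10. ∎

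Add $r_0$ to the language and replace $x$ by a copy independent of it. This leaves $\sigma$ and (3) unchanged. All the preceding statements remain valid, with exponents now in $\mathbb Q(r_0)$.

## 4. Proof of the main result

### 4.1. The half-dimensional case

The following proposition is the counterpart of the case $n=2m$ in [8].

**Proposition 14.** *Let $u,v\in\mathcal O^l$ and $0<\beta<l\tau$. Let $c$ be a tuple of finite entropy, independent of $([u]_\tau,[v]_\tau)$ over $B$. Let $\mathcal R\ni1$ be a finite set of $l\times l$ matrices over $\mathcal O$, definable over $B$, whose reductions act irreducibly on $\mathbb F^l$. Let $g$ be a matrix over $\mathcal O$ definable over $Bc$. The following conditions cannot all hold:*

1. *$H_\tau(u/B)=H_\tau(v/B)=\beta$ and $H_\tau(u,v/B)=2\beta$;*
2. *$H_\tau(u-av/Bc)\le\beta$ for all $a\in\mathcal R\cup\{g\}$;*
3. *for some $\kappa''>0$, both $H_s(v/B)$ and $H_s(g/B)$ are at least $\kappa''s$ for all $0<s\le\tau$.*

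*Proof.* Suppose they hold. We may round $u$ and $v$ to $\delta^\tau\mathbb Z^l$.

Choose a hyperfinite set $\Gamma$ of dimension $2\beta$ consisting of copies of $(u,v)$ over $B$. Its two projections and its set of differences have dimension at most $\beta$. Lemma 8 gives a hyperfinite set $X$ of copies of $v$ with

$$\dim X=\dim(X+X)=\beta.$$

Some element of $X$ has entropy $\beta$ over $BX$. Replacing $X$ by a copy over $B$, we may assume that this element is $v$. Replacing it again by a copy over $Bv$, we may assume that $(u,v,c)$ is independent of $X$ over $B$. Add $X$ to $B$.

Let $v'$ be a copy of $v$ over $Bu$, independent of $(v,c)$. Then $v'\in X$, and $u,v,v'$ are independent over $Bc$. Fix $a\in\mathcal R\cup\{g\}$. At scale $\delta^\tau$, each of the pairs

$$(v,v')\quad\text{and}\quad(u-av,\ u-v')$$

has entropy at most $2\beta$ and determines $v'-av$. Together they determine $(u,v,v')$. By (2),

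$$H_\tau(v'-av/Bc)\le2\beta+2\beta-3\beta=\beta.$$

Write $\pi(y,y')=y'-ay$. It follows that the set

$$Y=\{q\in X\times X:[\pi q]_\tau=[v'-av]_\tau\}$$

has dimension at least $\beta$. Take points of $X\times X$ whose images under $\pi$ are $2l\delta^\tau$-separated. The translates of $Y$ by these points are disjoint subsets of $(X+X)^2$, which has dimension $2\beta$. Hence

$$\mathcal N_{\delta^\tau}(X-aX)\le\delta^{-\beta-\epsilon}\quad\text{for every standard }\epsilon>0.\tag{8}$$

Let $\epsilon$ be a rational constant given by Theorem 5 for $l$, $\kappa''$ and $\beta/\tau$. Put $\delta'=\delta^\tau$. Let $\mathcal A$ consist of all matrices $a$ of norm at most $\delta'^{-\epsilon}$ with

$$\mathcal N_{\delta'}(X+aX)\le\delta'^{-\epsilon/2}\mathcal N_{\delta'}(X).$$

This set is definable over $B$. By (8), it contains $-g$ and $-\mathcal R$.

Since $-g\in\mathcal A$ and $v\in X$, condition 3 gives the lower bounds on covering numbers required by Theorem 5 at scale $\delta'$. Because of the allowed factor $\delta'^{\epsilon}$, it is enough to check them at finitely many scales $\delta^s$. A subspace $W$ violating the last hypothesis of that theorem would reduce, through an orthonormal basis, to a proper nonzero $\bar{\mathcal R}$-invariant subspace of $\mathbb F^l$.

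So Theorem 5 applies, by transfer. Its conclusion contradicts the definition of $\mathcal A$ and the equality $\dim(X+X)=\dim X$. ∎

### 4.2. Sums and intersections of tight fields

Let $z\in\mathcal O^N$ be balanced, and let $\mathcal M$ be the fraction field of the ring of named germs on $\mathbb R^N$. By Lemma 11, elements of $\mathcal M$ are tame at $z$, and evaluation followed by reduction embeds $\mathcal M$ in $\mathbb F$. We regard $\mathcal M^N$ as a space of meromorphic $1$-forms, and write $\langle P\rangle$ for the row space of a matrix $P$ over $\mathcal M$.

For a subspace $M\subset\mathcal M^N$, with a basis given by the rows of $P$, put

$$\eta(M)=H_{t_0}\bigl(P([z]_{r_0})\,z\ /\ [z]_{r_0}\bigr).$$

Linear relations over $\mathcal M$ evaluate to exact relations over $\mathcal O$. So $\eta$ does not depend on the basis, and it is submodular by (2). Write $\Delta_0=\Delta(r_0,t_0)$. By (5), $\eta(M)\ge\Delta_0\dim M$. Call $M$ *tight* if equality holds.

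**Lemma 15.** *Sums and intersections of tight subspaces are tight. If $f$ is a tight submersion, then $\langle df\rangle$ is tight. If a named submersion sends a balanced point $z'$ to $z$, it pulls back tight subspaces at $z$ to tight subspaces at $z'$.*

*Proof.* The function $\eta-\Delta_0\dim$ is nonnegative and submodular, so its zeros form a lattice. The second claim follows from (L1) and (7). For the third, (L1) and (L2) identify the value of $\eta$ on the pullback of $M$ with $H_{t_0}(P([z]_{r_0})z/[z']_{r_0})$. This is at most $\eta(M)$. ∎

We will often use the following rule. Let $P,P',P''$ be bases of three tight subspaces whose sum is direct, and let $g,g'$ be matrices. Then

$$\langle P-gP'\rangle\text{ and }\langle P'-g'P''\rangle\text{ tight}\ \Longrightarrow\ \langle P-gg'P''\rangle\text{ tight}.\tag{9}$$

Indeed, the last space is the intersection of the sum of the first two with $\langle P\rangle+\langle P''\rangle$.

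**A path along the fibres.** We construct points $x^0=x,x^1,\dots,x^k$ with $\varphi_j(x^j)=\varphi_j(x^{j-1})$. Write $x^{j-1}=(w,\theta)$ in coordinates with $w=\varphi_j(x^{j-1})$. Let $x^j=(w,\theta')$, where $\theta'$ is a copy of $[\theta]_1$ over $[w]_1$, independent of the roundings at scale $\delta$ of all earlier points.

Each $x^j$ is balanced, and every $\varphi_i$ is tight at it. The paths satisfying the $k$ fibre equations form the germ of a manifold, with named coordinates. By Lemma 12 and induction, $z=(x^0,\dots,x^k)$ is a balanced point of this manifold. From now on $z$ denotes this path.

Since $\sum p_i>1$, condition (1) gives $\bigcap_iV_i=0$. Thus

$$\sum_i\ker d\varphi_i=\mathbb R^n\quad\text{at every point}.\tag{10}$$

It follows that $z\mapsto(x^0,x^k)$ is a submersion at the origin. By subadditivity of entropy, the submersions

$$x^k,\qquad(x^0,x^k),\qquad(\varphi_i(x^0),x^k)\tag{11}$$

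are all tight at $z$.

By Lemma 7, each $\langle dx^j\rangle$ is homogeneous in the lattice of tight subspaces. Consecutive ones share the nonzero subspace $\langle d(\varphi_j(x^j))\rangle$. So their sum, the whole space of forms, is homogeneous.

### 4.3. Tight fields do not move along fibres

**Proposition 16.** *Let $f$ be a tight submersion of positive rank at the path $z$. Choose coordinates $z=(w,\theta)$ with $w=f(z)$. Every tight subspace $M\subset\langle dw\rangle$ has a basis whose coefficients do not depend on $\theta$.*

*Proof.* Let $\theta_1,\theta_2,\dots$ be independent copies of $[\theta]_1$ over $[w]_1$. By Lemma 12, each $z_e=(w,\theta_1,\dots,\theta_e)$ is balanced. Let $N_e$ be its number of coordinates and $\mathcal M_e$ its field of germs.

As above, the forms on each of the $e$ paths span a homogeneous subspace. These subspaces share $\langle dw\rangle$, so $\mathcal M_e^{N_e}$ is homogeneous. Let $l_e$ be the dimension of its atoms. By Lemma 15, $l_e$ is nonincreasing. Fix $e$ with $l_{e+1}=l_e=l$. Atoms at $z_e$ then remain atoms at $z_{e+1}$.

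*Coordinates.* Write $\mathcal M_e^{N_e}=L_1\oplus\dots\oplus L_q$ as a direct sum of atoms. We have $q\ge4$, because $\langle dx^0\rangle$ and $\langle dx^k\rangle$ meet trivially and neither is an atom. A third atom in $L_1+L_a$ is the graph of an isomorphism. So we can choose bases $P_a$ of $L_a$ such that every $\langle P_1-P_a\rangle$ is tight.

By (9), all $\langle P_a-P_b\rangle$ are tight. By (9) again, for an $l\times l$ matrix $g$ over $\mathcal M_{e+1}$, the tightness of $\langle P_a-gP_b\rangle$ does not depend on the pair $a\ne b$. Call $g$ a *multiplier* if this space is tight.

Let $M'\subset L_1+\dots+L_q$ be tight, at $z_e$ or at $z_{e+1}$. Choose a maximal set $S$ of indices such that $L_S=\sum_{b\in S}L_b$ meets $M'$ trivially. Since the $L_a$ are atoms, $L_S$ is a complement of $M'$. So $M'$ has a basis formed by the rows of

$$P_a-\sum_{b\in S}g_{ab}P_b\qquad(a\notin S).\tag{12}$$

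Each $g_{ab}$ is a multiplier, because

$$\langle P_a-g_{ab}P_b\rangle=\bigl(M'\cap(L_a+L_S)+L_{S\setminus\{b\}}\bigr)\cap(L_a+L_b).$$

*Irreducibility.* Consider the starting point $x^0$ of the first path, and the tight subspaces $\langle dx^0\rangle$ and $\langle d(\varphi_i(x^0))\rangle$. Let $\mathcal R$ consist of the identity and the finitely many multipliers over $\mathcal M_e$ that describe them in (12).

Let $W\subset\mathbb F^l$ be a space of row vectors invariant under $\bar{\mathcal R}$, and put $\tilde W=\bigoplus_aW\bar P_a$. By (12), $\tilde W$ meets the reduction of each of these tight subspaces in the same proportion $\dim W/l$ of its dimension. Hence $U=\tilde W\cap\overline{\langle dx^0\rangle}$ satisfies

$$\sum_ip_i\dim(U\cap\bar V_i)=\dim U=n\dim W/l.$$

By (1), $W$ is $0$ or $\mathbb F^l$. Taking annihilators, $\bar{\mathcal R}$ is also irreducible on column vectors.

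*A moving multiplier.* Suppose the proposition fails for $M$. The subspace $M(w,\theta_{e+1})$ is tight at $z_{e+1}$ and lies in $L_1+\dots+L_q$. One of its multipliers $g$ in (12) must have an entry $\gamma$ with a nonzero derivative in $\theta_{e+1}$. Otherwise the reduced echelon basis of $M$ would be independent of $\theta$.

We apply Proposition 14 with $B=\{[z_e]_{r_0}\}$, $c=[z_{e+1}]_{r_0}$, $\beta=l\Delta_0$ and

$$u=\delta^{-r_0}P_1\,(z_e-[z_e]_{r_0}),\qquad v=\delta^{-r_0}P_2\,(z_e-[z_e]_{r_0}).$$

Here $P_1$, $P_2$ and $\mathcal R$ are evaluated at $[z_e]_{r_0}$, and $g$ at $c$. Lemma 13 gives $0<\beta<l\tau$.

The map $z_{e+1}\mapsto z_e$ is a tight submersion. By (7),

$$[z_{e+1}]_r\text{ is independent of }[z_e]_t\text{ over }[z_e]_r\qquad(r\le t).\tag{13}$$

This gives the required independence of $c$. Conditions 1 and 2 express the tightness of $L_1$, $L_2$, $L_1+L_2$ and the spaces $\langle P_1-aP_2\rangle$. For $s\le\tau$, (5) and Lemma 13 give $H_s(v/B)\ge\kappa's$.

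Finally, by Lemma 11 the reduced differential of $(z_e,\gamma)$ has rank $N_e+1$. So (6) gives $H_s(\gamma/[z_e]_s)\ge\sigma(s)$, where $\gamma$ is evaluated at $z_{e+1}$. Since $s\le r_0$, evaluating at $c$ instead makes no difference at scale $\delta^s$. By (13), we may also replace the condition $[z_e]_s$ by $[z_e]_{r_0}$. Thus

$$H_s(g/B)\ge\sigma(s)\ge\kappa s/n.$$

All three conditions of Proposition 14 hold, which is impossible. ∎

### 4.4. Concluding proof

*Proof of Theorem 1.* We work on the manifold of paths, and now write $x$ and $y$ for the endpoint maps $x^0$ and $x^k$. Proposition 16 applies to the submersions (11). Let $l$ be the dimension of the atoms.

Choose two distinct atoms in $\langle dy\rangle$, with bases $\lambda,\lambda'$ such that $\langle\lambda-\lambda'\rangle$ is tight. By Proposition 16 for $f=y$, we can take both bases with coefficients depending only on $y$.

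Every atom in $\langle dx\rangle$ is perspective to $\langle\lambda\rangle$. It therefore has a basis $\omega$ such that $\langle\lambda-\omega\rangle$ is tight. Call such a basis *normalized*. The subspace $\langle\lambda-\omega\rangle$ and the basis $\lambda$ determine $\omega$, so Proposition 16 gives two facts.

- The coefficients of a normalized basis depend only on $(x,y)$.
- If the atom lies in $\langle d(\varphi_i(x))\rangle$, then $\omega$ is a combination of the forms $d(\varphi_i(x))$ with coefficients depending only on $(\varphi_i(x),y)$.

Decompose $\langle dx\rangle$ as a direct sum of atoms with normalized bases $\omega_1,\dots,\omega_q$. Write any other normalized basis as $\omega=\sum_ag_a\omega_a$. We claim that the matrices $g_a$ depend only on $y$.

Add $\sum_{b\neq a}\langle\omega_b\rangle$ to $\langle\lambda-\omega\rangle$ and intersect with $\langle\lambda\rangle+\langle\omega_a\rangle$. This shows that $\langle\lambda-g_a\omega_a\rangle$ is tight. By (9), $\langle\omega_a-\lambda'\rangle$ is tight, and then so is $\langle\lambda-g_a\lambda'\rangle$. The last space lies in $\langle dy\rangle$, so Proposition 16 proves the claim.

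Decompose each $\langle d(\varphi_i(x))\rangle$ into atoms with normalized bases as well. Only finitely many meromorphic germs are now involved. Choose a real path near the origin at which they are all analytic and all these bases remain independent. Freeze $y$ at its endpoint.

Near its starting point we obtain an analytic coframe, formed by the rows of $\omega_1,\dots,\omega_q$. Let $\Xi$ be the real span of this coframe. By the claim and the two facts above, each $V_i$ is spanned by an $m_i$-dimensional subspace $\Xi_i\subset\Xi$ consisting of pullbacks of $1$-forms under $\varphi_i$.

We show that the forms in $\Xi$ are closed. Fix a point, identify $\Xi$ with the cotangent space there, and take $\xi\in\ker d\varphi_j$. Consider the endomorphism

$$T(\omega)=\iota_\xi\,d\omega.$$

For $\omega\in\Xi_i$, the $2$-form $d\omega$ is a pullback under $\varphi_i$. Hence $T(V_i)\subset V_i$ for every $i$, and $T(V_j)=0$. If $T\ne0$, its kernel and image are both proper and nonzero. Since

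$$m_i\le\dim(V_i\cap\ker T)+\dim(V_i\cap\operatorname{im}T),$$

condition (1) gives $n<\dim\ker T+\dim\operatorname{im}T=n$. So $T=0$. By (10), $d\omega=0$ for every $\omega\in\Xi$.

Primitives of the coframe are analytic coordinates in which every $V_i$ is constant. The web is thus parallelizable near a point of $\Omega$, as required. ∎

## 5. Images of fractal sets

### 5.1. Proof of Theorem 2

Assume statement 1, and let $\epsilon$ be given by Theorem 1 with $\kappa=\alpha/2$. Let $\zeta>0$ be small.

Cover each $\varphi_i(A)$ by countably many closed sets of upper box dimension at most $\dim_P\varphi_i(A)+\zeta$. By countable stability and Frostman's lemma [13], there is a compact $A'\subset A$ whose images satisfy these bounds and which carries a probability measure $\mu$ with $\mu(\mathbf B(x,\rho))\ll\rho^{\alpha-\zeta}$.

For small $\delta$, pigeonholing gives a family of $\delta$-cubes whose masses agree within a factor of two and whose total mass is $\gg1/\log(1/\delta)$. The part of $A'$ in these cubes satisfies the hypotheses of Theorem 1. Hence

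$$\sum_ip_i\bigl(\dim_P\varphi_i(A)+\zeta\bigr)\ge\alpha+\epsilon.$$

Letting $\zeta\to0$ gives statement 2.

Conversely, suppose the web is parallelizable near a point. In suitable coordinates, each $\varphi_i$ is then a Lipschitz function of a linear map $\Lambda_i:\mathbb R^n\to\mathbb R^{m_i}$. We use sets of polynomials in the entries of these maps, as in Konyagin and Łaba [12].

Fix $\epsilon>0$ and put $\beta=\alpha/n$. Let $\Gamma_d\subset\mathbb R$ be the additive group generated by the monomials of degree at most $d$ in the entries of the $\Lambda_i$. Its rank grows at most polynomially. So for some $d$,

$$\operatorname{rank}\Gamma_{d+1}\le(1+\epsilon/2)\operatorname{rank}\Gamma_d.$$

Let $D$ be a large box in $\Gamma_d$. All coordinates of all points of $\Lambda_i(D^n)$ then lie in a set $D'\subset\Gamma_{d+1}$ with $|D'|\le|D|^{1+\epsilon}$.

Put $\rho=|D|^{-1/\beta}$. Take independent uniform random variables $t_j\in[1,2]$, and set

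$$S=\Bigl\{\sum_{j\ge1}\rho^jt_js_j:s_j\in D\Bigr\}.$$

Define $S'$ in the same way from $D'$. The upper box dimensions of $S$ and $S'$ are at most $\beta$ and $(1+\epsilon)\beta$ respectively.

Let $s<\beta$. If two digit sequences first differ at place $j$, integrating over $t_j$ shows that the expected $(-s)$-th power of the distance between the corresponding points is $\ll\rho^{-js}$. The natural measure on $S$ therefore has expected $s$-energy

$$\ll\sum_j|D|^{-j}\rho^{-js}<\infty.$$

So $\dim_HS=\beta$ almost surely, and $\dim_HS^n=\alpha$.

Let $A$ be a small homothetic copy of $S^n$ in the coordinate neighbourhood. Since $\Lambda_i(S^n)\subset(S')^{m_i}$, we get $\sum_ip_i\dim_P\varphi_i(A)\le(1+\epsilon)\alpha$. As $\epsilon$ is arbitrary, statement 2 fails for any compact neighbourhood $K$ of the point. ∎

### 5.2. Distances and radial projections

*Proof of Corollary 3.* Off the excluded hyperplanes, any $n$ of the vectors $x-a_i$ are independent. Both webs are therefore simple with equal weights. By Theorem 2, it remains to decide whether they are parallelizable. When $k=n+1$, let $b_1,\dots,b_{n+1}$ be the barycentric coordinates.

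Put $r_i=|x-a_i|^2$, and suppose the distance web is parallelizable. The linear relation among $n+1$ linear forms gives a local identity $\sum_if_i(r_i)=0$ with $f_i'\ne0$. Differentiating, we find that the numbers $f_i'(r_i)$ are proportional to the $b_i(x)$. So $b_1/b_2$ is locally a function of $(r_1,r_2)$.

The level set of $(r_1,r_2)$ through $x$ is an $(n-2)$-sphere. As $n\ge3$, any open piece of it spans the hyperplane through $x$ orthogonal to $a_2-a_1$. On the other hand, each level set of $b_1/b_2$ lies in a hyperplane through $a_3$. Hence $x-a_3$ is orthogonal to $a_2-a_1$ for an open set of $x$, which is absurd.

For radial projections from $n+2$ points, let

$$[ij]=\det(a_i-x,\ a_j-x,\ a_5-x,\ \dots,\ a_{n+2}-x).$$

The ratio $[12][34]/([13][24])$ is a linear invariant of the $n+2$ tangent lines, so it is locally constant for a parallelizable web. But its four factors are affine functions of $x$ vanishing on four distinct hyperplanes. The web is therefore not parallelizable.

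For $n+1$ points, the lines through $a_i$ are the level sets of the ratios $b_j/b_{j'}$ with $j,j'\ne i$. In the coordinates $\log|b_j/b_{n+1}|$, these become parallel lines. The construction of Section 5.1 then gives the last assertion. ∎

### 5.3. Products of sets on a submanifold

*Proof of Corollary 4.* Cover $K$ by finitely many compact pieces, each lying in a chart of $Z$. In each chart the coordinate functions, with weights $n/k$, form a simple web. If this web were parallelizable, each coordinate would be an invertible function of a linear form, and a piece of $Z$ would become affine. So Theorem 1 applies, with $\alpha=\kappa=n\beta$.

Suppose the bound fails. For one of the pieces, its intersection $A$ with $\prod_iS_i$ satisfies $\mathcal N_\delta(A)\gg\delta^{-n\beta+\epsilon}$. Using $n$ of the coordinates,

$$\mathcal N_\delta(A\cap \mathbf B(x,\rho))\ll\delta^{-n\epsilon}(\rho/\delta)^{n\beta}\ll\delta^{-(n+1)\epsilon}\rho^{n\beta}\mathcal N_\delta(A).$$

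Each coordinate image of $A$ has covering number $\ll\delta^{-\beta-\epsilon}$. For small $\epsilon$, this contradicts Theorem 1. ∎
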